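\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\full}[1]{[[#1]]}

\begin{document}

\title[Bounded displacement and the Haagerup property]{Permutations of the integers with bounded displacement and the failure of the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the group of permutations of $\Z$ with bounded displacement does not have the Haagerup property. In fact, we construct an explicit finitely generated subgroup which has no proper affine isometric action on any Banach space of non-trivial type. The obstruction is that this subgroup contains exponentially many commuting copies of itself which can be operated simultaneously at polynomial cost. We deduce that the topological full group of a two-sided sofic shift has the Haagerup property if and only if the shift has zero entropy. We also obtain a free minimal action of $\Z^2$ on the Cantor set whose topological full group does not have the Haagerup property.
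\end{abstract}

\maketitle

\setlength{\parindent}{0pt} \setlength{\parskip}{0.4cm}

\section{Introduction}

This paper is about the wobbling group $W(\Z)$, which consists of all permutations $g$ of $\Z$ such that $\sup_j \abs{g(j)-j}$ is finite. Bijections with bounded displacement appeared in the study of paradoxical decompositions (\cite{Gro}, \cite{D-S-S}). They also arise in topological dynamics: the topological full group of a homeomorphism of the Cantor set (\cite{G-P-S}, \cite{Mat1}) acts on each infinite orbit by elements of $W(\Z)$. A basic problem is to find out how much the geometry of the line restricts the analytic properties of a group which acts faithfully in this way.

The best known restriction is due to K. Juschenko and N. Monod. They used $W(\Z)$ in \cite{Ju-Mo} to prove that the topological full group of a minimal homeomorphism of the Cantor set is amenable. N. Matte Bon obtained amenability from a bound on the word complexity of a subshift in \cite{MB}. Some hypothesis is necessary, because $W(\Z)$ contains non-abelian free groups (\cite{vD}), and the topological full group of a full shift contains all right-angled Artin groups (\cite{Sal}). In addition, G. Elek and N. Monod found a minimal action of $\Z^2$ whose topological full group has non-abelian free subgroups (\cite{El-Mo}). However, free groups and right-angled Artin groups still have the Haagerup property, that is, they act properly by affine isometries on Hilbert spaces.

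The usual obstruction to the Haagerup property is not available here. K. Juschenko and M. de la Salle showed that the wobbling group of a space of uniform subexponential growth has no infinite subgroup with property (T) (\cite{Ju-dlS}; a similar observation is attributed to D. Kazhdan in \cite{Gro}). Y. Cornulier excluded infinite subgroups with weaker rigidity properties in \cite{Cor}, \S~7. This leads to the question whether $W(\Z)$ has the Haagerup property. To our knowledge, it has remained open, and so have the corresponding questions for topological full groups of two-sided full shifts and of minimal actions of $\Z^2$.

Results on related groups point in both directions. Thompson's group $V$ and, more generally, the topological full groups of one-sided shifts of finite type have the Haagerup property (\cite{Far}, \cite{Mat2}). On the other hand, F. Fournier-Facio, R. Sauer and E. Schesler recently proved that the Brin--Thompson groups $nV$ have property (T) for large $n$ (\cite{F-S-S}). By the above, these groups cannot embed into $W(\Z)$. The closest negative result we know of is due to N. Matte Bon, V. Nekrashevych and T. Zheng (\cite{M-N-Z}). They show that contracting regular branch groups have no proper commensurating actions. This applies to Grigorchuk's group, which is a subgroup of $W(\Z)$. But that group is amenable, so it does have the Haagerup property.

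Our main result is that $W(\Z)$ does not have the Haagerup property. We construct a finitely generated subgroup $\Gamma$ of $W(\Z)$ which has no proper affine isometric action on any Banach space of non-trivial type (Theorem~\ref{thm-main}). This class of spaces includes all uniformly convex spaces. It follows that $\Gamma$ does not act properly on any $L^p$-space with $1 \leq p < \infty$.

Let us describe the argument. The group $\Gamma$ moves a reading head with five internal states along binary words. It is a variant of the groups of reversible finite-state machines in \cite{B-K-S}. If we insert a fixed label of length $n$ after each letter of a word, then $\Gamma$ can simulate itself on the labelled word. The $2^n$ labels give $2^n$ commuting copies of $\Gamma$ inside $\Gamma$, and one step can be carried out in exponentially many of these copies at once by an element whose length is polynomial in $n$. Now let $\Gamma$ act on a Banach space. A Fourier estimate shows that, after averaging a given point over a suitable finite subgroup, the generators of one of the copies move the new point at most half as far as the generators of $\Gamma$ moved the old one. Repeating this, we obtain a convergent sequence of points whose limit is almost fixed by infinitely many group elements.

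Two of the tools have well-known predecessors. V. Lafforgue used the exponential decay of vector-valued Fourier transforms to make sequences of averages converge in his work \cite{Laf} on strong Banach property (T). Our estimates for word lengths combine the commutator argument of H. Matui for finite generation (\cite{Mat1}, see also \cite{Nek}) with D. Barrington's method of computing conjunctions in the alternating group on five letters (\cite{Bar}).

We give two applications to topological full groups. First, for a sofic shift, the topological full group has the Haagerup property precisely when the entropy is zero, and in that case it is even amenable (Theorem~\ref{thm-sofic}). Secondly, $\Gamma$ embeds into the topological full group of a free minimal action of $\Z^2$ (Theorem~\ref{thm-Zd}). Thus the theorem of Juschenko and Monod fails in rank two even if amenability is weakened to the Haagerup property.

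The sections are arranged as follows. In \S~\ref{prelim}, we fix our conventions and prove the Fourier estimate. In \S~\ref{sec-par}, we isolate a condition on a finitely generated group, the parallelization condition, and show that it rules out proper actions. The group $\Gamma$ is constructed in \S~\ref{sec-Gamma}, where we verify this condition. Topological full groups are treated in \S~\ref{sec-full}. We close in \S~\ref{future} with some questions which our method does not answer.

\section{Preliminaries}
\label{prelim}

\subsection{Conventions}

All groups are discrete, and all Banach spaces are real. Permutations are composed from right to left, and $[g,h] = ghg^{-1}h^{-1}$. When a generating set has been fixed, $\abs{g}$ is the word length of $g$. The symbol $\Av$ stands for the average over a finite set with respect to the uniform measure.

An affine isometric action of a group $G$ on a Banach space $E$ is called proper if the set $\{g \in G : \norm{gx-x} \leq R\}$ is finite for all $x \in E$ and $R>0$. A countable group has the Haagerup property if and only if it has a proper affine isometric action on a Hilbert space. An arbitrary group has the Haagerup property if and only if all its finitely generated subgroups do. The property passes to subgroups and holds for amenable groups. We refer to \cite{C-C-J-J-V} for these facts.

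A Banach space $E$ has non-trivial type if there are $\tau \in (1,2]$ and $C>0$ such that
\[
  \Big( \Av_{\varepsilon \in \{\pm 1\}^N} \Big\lVert \sum_{i=1}^N \varepsilon_i x_i \Big\rVert^2 \Big)^{1/2} \leq C \Big( \sum_{i=1}^N \norm{x_i}^{\tau} \Big)^{1/\tau}
\]
for all $N \geq 1$ and $x_1, \dotsc, x_N \in E$. Uniformly convex spaces, in particular Hilbert spaces and $L^p$-spaces with $1<p<\infty$, have non-trivial type.

\subsection{Walsh coefficients}

For $a,b \in \F_2^r$, we write $a \cdot b = \sum_i a_i b_i \in \F_2$. Given a function $f$ from $\F_2^r$ to a Banach space, we set
\[
  \hat{f}(b) = \Av_{a \in \F_2^r} \, (-1)^{a \cdot b} f(a).
\]
The next lemma is a weak form of J. Bourgain's Hausdorff--Young inequality from \cite{Bou}. For Hilbert spaces, it holds with $r_0=1$ by Parseval's identity. We include a direct proof of the general case.

\begin{lemma}
\label{walsh}
Let $E$ be a Banach space of non-trivial type. There is an integer $r_0 \geq 1$ such that for all $r \geq 1$ and all $f \colon \F_2^r \to E$,
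\[
  \Av_b \norm{\hat{f}(b)}^2 \leq 2^{-\lfloor r/r_0 \rfloor} \, \Av_a \norm{f(a)}^2 .
\]
\end{lemma}
\begin{proof}
Let $T_r$ be the smallest constant with $\Av_b \norm{\hat{f}(b)}^2 \leq T_r \, \Av_a \norm{f(a)}^2$ for all $f \colon \F_2^r \to E$. Convexity gives $T_r \leq 1$. Transforming in two groups of variables, one after the other, gives $T_{r+r'} \leq T_r T_{r'}$. So it is enough to find $r_0$ with $T_{r_0} \leq 1/2$.

Choose $N \geq 2$ with $C^2 N^{2/\tau-2} \leq 1/4$. By the type inequality and H\"older's inequality,
\begin{equation}
\label{rad}
  \Av_{\varepsilon} \Big\lVert \frac{1}{N} \sum_{i=1}^N \varepsilon_i x_i \Big\rVert^2 \leq \frac{1}{4N} \sum_{i=1}^N \norm{x_i}^2
\end{equation}
for all $x_1, \dotsc, x_N \in E$. Put $r_0 = N+2$, and let $a_1, \dotsc, a_N$ be independent and uniformly distributed in $\F_2^{r_0}$. For $f \colon \F_2^{r_0} \to E$, Jensen's inequality yields
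\begin{equation}
\label{jensen}
  \Av_b \norm{\hat{f}(b)}^2 \leq \Av_{a_1, \dotsc, a_N} \, \Av_b \Big\lVert \frac{1}{N} \sum_{i=1}^N (-1)^{a_i \cdot b} f(a_i) \Big\rVert^2 .
\end{equation}
Let $\mathcal{E}$ be the event that $a_2-a_1, \dotsc, a_N-a_1$ are linearly independent. It fails with probability at most $2^{N-1-r_0} \leq 1/4$. As $\mathcal{E}$ is invariant under simultaneous translation of all the $a_i$, it is independent of each single $a_i$.

If $\mathcal{E}$ holds, then the signs $(-1)^{(a_i-a_1) \cdot b}$, $2 \leq i \leq N$, are independent and uniform as functions of $b$. A common sign does not change the norm. Hence by \eqref{rad}, the inner average in \eqref{jensen} is at most $\frac{1}{4N} \sum_i \norm{f(a_i)}^2$. If $\mathcal{E}$ fails, the inner average is at most $\frac{1}{N} \sum_i \norm{f(a_i)}^2$. Each of the two cases therefore contributes at most $\frac14 \Av_a \norm{f(a)}^2$ to the right hand side of \eqref{jensen}.
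\end{proof}

\section{The parallelization condition}
\label{sec-par}

In this section, $G$ is a group generated by a finite set $S$ of involutions. For $r \geq 1$, let $P_r = (\F_2^r)^S$. Its elements are tuples $p = (p_s)_{s \in S}$ with $p_s \in \F_2^r$. For $s \in S$, an $s$-line is a subset of $P_r$ obtained by fixing the coordinates $p_t$ for all $t \neq s$. Thus $p \mapsto p_s$ identifies each $s$-line with $\F_2^r$. The $s$-line through $p$ is denoted by $L_s(p)$.

\begin{definition}
\label{def-par}
We say that $(G,S)$ satisfies the parallelization condition if there are numbers $D_r \geq 1$ with $\frac{1}{r} \log D_r \to 0$ and, for every $r \geq 1$, injective homomorphisms $\varphi_p \colon G \to G$, $p \in P_r$, with the following properties:
\begin{itemize}
\item[(P1)] The subgroups $\varphi_p(G)$ and $\varphi_{p'}(G)$ commute whenever $p \neq p'$ in $P_r$.
\item[(P2)] For every $s \in S$, every $s$-line $L \subseteq P_r$ and every $a \in \F_2^r$, the element
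\[
  c_{s,L}(a) = \prod_{p \in L} \varphi_p(s)^{a \cdot p_s}
\]
has word length at most $D_r$.
\end{itemize}
\end{definition}

The factors $\varphi_p(s)$ in (P2) are commuting involutions, so $c_{s,L}$ is a homomorphism from $\F_2^r$ to $G$. For $a \neq 0$, the product has $2^{r-1}$ non-trivial factors. The point of (P2) is that it is nevertheless short.

\begin{proposition}
\label{halving}
Assume that $G$ is perfect and that $(G,S)$ satisfies the parallelization condition. Let $E$ be a Banach space of non-trivial type. Then there is a constant $K$ with the following property. Suppose that $G$ acts on $E$ by affine isometries, and that $x \in E$ and $\delta \geq 0$ satisfy $\norm{sx-x} \leq \delta$ for all $s \in S$. Then there are $y \in E$ and an injective homomorphism $\varphi \colon G \to G$ such that
\[
  \norm{y-x} \leq K \delta \quad \text{and} \quad \norm{\varphi(s)y-y} \leq \delta/2 \ \text{ for all } s \in S.
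\]
\end{proposition}
\begin{proof}
We first choose the constants. Every $s \in S$ is a product of commutators. Since $S$ consists of involutions, $s$ is therefore represented by a word $\omega_s$ in the alphabet $S$ in which each letter occurs an even number of times. Let $B$ be the maximal length of these words. With $r_0$ from Lemma~\ref{walsh}, set
\[
  \eta_r = \big( 2 \abs{S} \, 2^{-\lfloor r/r_0 \rfloor} \big)^{1/2} D_r .
\]
Then $\eta_r \to 0$. Fix $r$ such that $4B\eta_r \leq 1$ and $\abs{S} 2^{-r} \leq 1/2$, and put $K = \abs{S} D_r$. These choices do not depend on the action.

Next we choose one of the copies of $G$. For $s \in S$ and an $s$-line $L$, define $f_{s,L} \colon \F_2^r \to E$ by $f_{s,L}(a) = c_{s,L}(a)x - x$. By (P2), all values of $f_{s,L}$ have norm at most $D_r \delta$. For $p \in P_r$, let
\[
  v_s(p) = \hat{f}_{s,L_s(p)}(p_s).
\]
We apply Lemma~\ref{walsh} on each $s$-line, average over these lines and sum over $s$. This gives
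\[
  \Av_{p \in P_r} \sum_{s \in S} \norm{v_s(p)}^2 \leq \tfrac12 \eta_r^2 \delta^2 .
\]
At least half of the points $p \in P_r$ satisfy $p_s \neq 0$ for all $s$. Hence we can fix $p \in P_r$ such that
\begin{equation}
\label{good-p}
  p_s \neq 0 \quad \text{and} \quad \norm{v_s(p)} \leq \eta_r \delta \quad \text{for all } s \in S.
\end{equation}
We take $\varphi = \varphi_p$.

To construct $y$, abbreviate $c_{s,L_s(p)}$ to $c_s$. Let $H_s = \{a \in \F_2^r : a \cdot p_s = 0\}$. This subgroup has index two, and we choose $a_s \notin H_s$. Let $Z$ be the subgroup of $G$ generated by the elements $\varphi_{p'}(s)$ with $s \in S$ and $p' \in L_s(p) \setminus \{p\}$. The sets $L_s(p) \setminus \{p\}$, $s \in S$, are pairwise disjoint. So by (P1), the group $Z$ is generated by commuting involutions, and it commutes with $\varphi(G)$. By the definition of $c_s$,
\begin{equation}
\label{twist}
  c_s(H_s) \subseteq Z \quad \text{and} \quad c_s(a_s) = \varphi(s) z_s \ \text{ for some } z_s \in Z.
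\end{equation}
Define $M_s \colon E \to E$ by $M_s \xi = \Av_{a \in H_s} \, c_s(a) \xi$. This map is affine and $1$-Lipschitz. By \eqref{twist}, the maps $M_s$ commute with each other and with all the isometries $c_t(a_t)$. Set
\[
  y = \Big( \prod_{s \in S} M_s \Big) x .
\]
Then $\norm{y-x} \leq \sum_s \norm{M_s x - x} \leq K\delta$.

It remains to estimate the displacement of $y$. The point $c_s(a_s) M_s x$ is the average of $c_s(a)x$ over all $a \notin H_s$. Consequently $M_s x - c_s(a_s) M_s x = 2 v_s(p)$. Applying the maps $M_t$, $t \neq s$, to the two points on the left and using \eqref{good-p}, we obtain
\begin{equation}
\label{small}
  \norm{c_s(a_s) y - y} \leq 2 \eta_r \delta \quad \text{for all } s \in S.
\end{equation}
Now replace each letter $t$ of the word $\omega_s$ by $c_t(a_t) = \varphi(t) z_t$. Every $z_t$ occurs an even number of times, so these factors cancel, and the resulting product equals $\varphi(s)$. Thus \eqref{small} gives $\norm{\varphi(s)y - y} \leq 2B\eta_r\delta \leq \delta/2$.
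\end{proof}

The constant $K$ may be very large. This does no harm, because it is multiplied by a number which is halved in each step.

\begin{theorem}
\label{thm-crit}
Let $G$ be an infinite perfect group generated by a finite set $S$ of involutions, and assume that $(G,S)$ satisfies the parallelization condition. Let $G$ act by affine isometries on a Banach space $E$ of non-trivial type. Then there are $x \in E$ and injective homomorphisms $\psi_m \colon G \to G$ such that
\[
  \lim_{m \to \infty} \psi_m(g) x = x \quad \text{for all } g \in G.
\]
In particular, the action is not proper.
\end{theorem}
\begin{proof}
Take any $x_0 \in E$, and put $\delta = \max_{s} \norm{sx_0-x_0}$ and $\psi_0 = \mathrm{id}$. Suppose that we have found $x_m$ and $\psi_m$ with $\norm{\psi_m(s)x_m - x_m} \leq 2^{-m}\delta$ for all $s \in S$. Apply Proposition~\ref{halving} to the point $x_m$ and the action $(g,\xi) \mapsto \psi_m(g)\xi$. It provides a point $x_{m+1}$ and an injective homomorphism $\varphi$ such that $\psi_{m+1} = \psi_m \circ \varphi$ satisfies
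\[
  \norm{x_{m+1}-x_m} \leq 2^{-m} K \delta \quad \text{and} \quad \norm{\psi_{m+1}(s)x_{m+1} - x_{m+1}} \leq 2^{-m-1}\delta
\]
for all $s \in S$. The points $x_m$ converge to some $x \in E$, and $\norm{x-x_m} \leq 2^{1-m}K\delta$. For $g \in G$, it follows that
\[
  \norm{\psi_m(g)x - x} \leq \norm{\psi_m(g)x_m - x_m} + 2\norm{x-x_m} \leq (\abs{g}+4K) \, 2^{-m} \delta .
\]
This proves the first claim. If $F \subseteq G$ is finite, then $\psi_m(F)$ is contained in $\{g \in G : \norm{gx-x} \leq 1\}$ for large $m$. So this set has at least $\abs{F}$ elements. As $G$ is infinite, the set is infinite.
\end{proof}

\section{A group acting on words}
\label{sec-Gamma}

\subsection{The construction}

Let $Q = \{1,2,3,4,5\}$. For a non-empty finite word $u = u_1 \dotsm u_l$ in the letters $0$ and $1$, put $X_u = \{1, \dotsc, l\} \times Q$. We call the two coordinates of a point in $X_u$ its position and its state. Let $X$ be the disjoint union of all the sets $X_u$.

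Suppose that we are given $k \geq 1$, a subset $A \subseteq \{0,1\}^k$, a map $\lambda \colon Q \to \{1, \dotsc, k\}$ and $\pi \in \Alt(Q)$. We say that $A$ occurs in $u$ at $t$ if $0 \leq t \leq l-k$ and $u_{t+1} \dotsm u_{t+k} \in A$. The five-point sets
\begin{equation}
\label{five}
  \{(t+\lambda(q),q) : q \in Q\}, \qquad 0 \leq t \leq l-k,
\end{equation}
are pairwise disjoint, since each of their points determines $t$. This allows us to make the following definition.

\begin{definition}
\label{def-Gamma}
Let $\gamma(A,\lambda,\pi)$ be the permutation of $X$ which acts on each $X_u$ by
\[
  (t+\lambda(q),q) \mapsto (t+\lambda(\pi(q)),\pi(q))
\]
for all $q \in Q$ and all $t$ at which $A$ occurs in $u$, and which fixes all other points. Let $\Gamma$ be the group generated by all these permutations. Let $S$ be the finite set of all $\gamma(\{w\},\lambda,\pi)$ for which $w$ has length one or two and $\pi$ is a product of two disjoint transpositions.
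\end{definition}

For fixed $A$ and $\lambda$, the map $\pi \mapsto \gamma(A,\lambda,\pi)$ is a homomorphism. Hence $S$ consists of involutions, and $\Gamma$ is perfect because $\Alt(Q)$ is. For $\pi \neq 1$, the element $\gamma(\{w\},\lambda,\pi)$ acts non-trivially on $X_w$ and trivially on $X_u$ for all words $u$ shorter than $w$. So $\Gamma$ is infinite. Note also that $\gamma(A,\lambda,\pi)$ does not depend on the values of $\lambda$ at the fixed points of $\pi$.

\subsection{Word lengths}

For $A \subseteq \{0,1\}^k$, let $\ell(A)$ be the maximum over all $\lambda$ and $\pi$ of the word length of $\gamma(A,\lambda,\pi)$ with respect to $S$. We allow the value $\infty$ until we know that $S$ generates $\Gamma$. The second inequality below is Barrington's observation from \cite{Bar}.

\begin{lemma}
\label{boolean}
Let $A,A' \subseteq \{0,1\}^k$. If $A$ and $A'$ are disjoint, then $\ell(A \cup A') \leq \ell(A)+\ell(A')$. In general, $\ell(A \cap A') \leq 2\ell(A)+2\ell(A')$. Moreover, for $A^{(1)}, \dotsc, A^{(m)} \subseteq \{0,1\}^k$,
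\[
  \ell(A^{(1)} \cap \dotsb \cap A^{(m)}) \leq 4m^2 \max_i \ell(A^{(i)}).
\]
\end{lemma}
\begin{proof}
We compute separately on each of the sets \eqref{five}. This shows that $\gamma(A \cup A',\lambda,\pi) = \gamma(A,\lambda,\pi)\gamma(A',\lambda,\pi)$ for disjoint $A$ and $A'$, and that
\[
  \gamma(A \cap A',\lambda,[\pi,\pi']) = [\gamma(A,\lambda,\pi),\gamma(A',\lambda,\pi')]
\]
for arbitrary $A$ and $A'$. Every element of $\Alt(Q)$ is a commutator, so the first two claims follow. For the last one, intersect the sets in pairs and repeat. This takes $\lceil \log_2 m \rceil$ rounds, and each round multiplies the bound by at most $4$.
\end{proof}

A cylinder of length $k$ is a set of the form $A_1 \times \dotsb \times A_k$ with $A_i \subseteq \{0,1\}$.

\begin{lemma}
\label{cylinder}
Every cylinder $A$ of length $k$ satisfies $\ell(A) \leq 256 k^4$. In particular, $S$ generates $\Gamma$.
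\end{lemma}
\begin{proof}
Let $\ell_m$ be the maximal word length of $\gamma(A,\lambda,\pi)$, where $A$ is a cylinder of length at most $2^m+1$ and $\pi$ is a $3$-cycle. A cylinder of length at most two contains at most four words, and $(a\,b\,c) = (a\,b)(d\,e) \cdot (b\,c)(d\,e)$. Hence $\ell_0 \leq 8$. We claim that $\ell_{m+1} \leq 16 \ell_m$.

Put $h = 2^m+1$, and let $A = A_1 \times \dotsb \times A_k$ with $h < k \leq 2^{m+1}+1$. The cylinders
\[
  A' = A_1 \times \dotsb \times A_h \quad \text{and} \quad A'' = A_h \times \dotsb \times A_k
\]
have length at most $2^m+1$. The set $A$ occurs at $t$ if and only if $A'$ occurs at $t$ and $A''$ occurs at $t+h-1$.

We first treat a $3$-cycle $(x\,a\,y)$ with $\lambda(x)=\lambda(y)=h$. Let $z$ and $z'$ be the two remaining states. Assume that $\lambda(a) \leq h$. Define $\lambda'(a) = \lambda(a)$ and $\lambda'(q) = h$ for $q \neq a$, and let $\lambda''$ be the constant map with value $1$. Set
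\[
  g = \gamma(A',\lambda',(x\,a\,z)) \quad \text{and} \quad g' = \gamma(A'',\lambda'',(x\,y\,z')).
\]
On each $X_u$, both $g$ and $g'$ are products of disjoint $3$-cycles. Each of these cycles contains exactly one point with state $x$, and a cycle of $g$ can meet a cycle of $g'$ only in such a point. Thus every cycle of one permutation meets at most one cycle of the other. The pairs of cycles which meet correspond exactly to the numbers $t$ at which $A$ occurs, the common point being $(t+h,x)$. All other cycles cancel in the commutator. Since
\[
  [(x\,a\,z),(x\,y\,z')] = (x\,a\,y),
\]
we conclude that $[g,g'] = \gamma(A,\lambda,(x\,a\,y))$.

If $\lambda(a) > h$, we exchange the roles of the two cylinders. That is, we take $g = \gamma(A'',\lambda'',(x\,a\,z))$ with $\lambda''(a) = \lambda(a)-h+1$ and $\lambda''(q)=1$ for $q \neq a$, and $g' = \gamma(A',\lambda',(x\,y\,z'))$ with $\lambda'$ constant equal to $h$. The same computation applies. In both cases, $\gamma(A,\lambda,(x\,a\,y))$ has length at most $4\ell_m$.

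Now consider an arbitrary $3$-cycle $(a\,c\,b)$, and let $x$ and $y$ be its fixed points. We may assume that $\lambda(x)=\lambda(y)=h$. We have
\[
  (a\,c\,b) = (x\,c\,y)^{-1} \, (x\,a\,y) \, (x\,b\,y)^{-1} \, (x\,c\,y),
\]
so $\gamma(A,\lambda,(a\,c\,b))$ has length at most $16\ell_m$. This proves the claim, and hence $\ell_m \leq 8 \cdot 16^m$.

The least $m \geq 0$ with $k \leq 2^m+1$ satisfies $2^m \leq 2k$, and every element of $\Alt(Q)$ is a product of at most two $3$-cycles. Therefore $\ell(A) \leq 2 \cdot 8 \cdot (2k)^4 = 256k^4$. Finally, singletons are cylinders, so by Lemma~\ref{boolean}, $\ell(A)$ is finite for every subset $A$ of $\{0,1\}^k$.
\end{proof}

\subsection{Commuting copies}

Fix $n \geq 1$. For $p \in \{0,1\}^n$ and a word $w = w_1 \dotsm w_k$, let
\[
  w^p = w_1 \, p \, w_2 \, p \dotsm w_k \, p .
\]
For $\lambda \colon Q \to \{1, \dotsc, k\}$, let $\lambda_n(q) = (n+1)(\lambda(q)-1)+1$. This is the position of the letter $w_{\lambda(q)}$ in $w^p$.

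\begin{lemma}
\label{copies}
For every $p \in \{0,1\}^n$, there is an injective homomorphism $\varphi_p \colon \Gamma \to \Gamma$ such that
\begin{equation}
\label{phi}
  \varphi_p(\gamma(\{w\},\lambda,\pi)) = \gamma(\{w^p\},\lambda_n,\pi)
\end{equation}
for all $w$, $\lambda$ and $\pi$. For distinct $p,p' \in \{0,1\}^n$, the images of $\varphi_p$ and $\varphi_{p'}$ commute.
\end{lemma}
\begin{proof}
Let $u$ be a word of length $l$. Call $j \geq 1$ a $p$-position of $u$ if $j+n \leq l$ and $u_{j+1} \dotsm u_{j+n} = p$. The $p$-positions split into maximal arithmetic progressions with difference $n+1$. If $J$ is such a progression, then the letters $u_j$, $j \in J$, form a word $u_J$. Enumerating $J$ in increasing order, we identify $J \times Q$ with $X_{u_J}$.

For $g \in \Gamma$, let $\varphi_p(g)$ act on each of the sets $J \times Q \subseteq X_u$ in the way $g$ acts on $X_{u_J}$, and let it fix all other points. This defines a homomorphism $\Gamma \to \Sym(X)$. The occurrences of $w^p$ in $u$ correspond exactly to the occurrences of $w$ in the words $u_J$. This gives \eqref{phi}, and it follows that $\varphi_p(\Gamma) \subseteq \Gamma$.

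Every word $v$ is of the form $u_J$: take $u = v^p$ and the progression which starts at $1$. Hence $\varphi_p$ is injective. No position is both a $p$-position and a $p'$-position. So $\varphi_p(\Gamma)$ and $\varphi_{p'}(\Gamma)$ have disjoint supports, and they commute.
\end{proof}

\begin{proposition}
\label{Gamma-par}
The pair $(\Gamma,S)$ satisfies the parallelization condition, with $D_r = 2^{15} r (r\abs{S}+1)^6$.
\end{proposition}
\begin{proof}
Let $n = r\abs{S}$. We order $S$ and identify $P_r = (\F_2^r)^S$ with $\{0,1\}^n$ by concatenation. Lemma~\ref{copies} provides injective homomorphisms $\varphi_p$, $p \in P_r$, which satisfy (P1).

To verify (P2), let $s = \gamma(\{w\},\lambda,\pi)$ be in $S$, let $L$ be an $s$-line, and let $e_j$ be a standard basis vector of $\F_2^r$. The set $T = \{p \in L : e_j \cdot p_s = 1\}$ is a cylinder of length $n$. By \eqref{phi},
\[
  c_{s,L}(e_j) = \prod_{p \in T} \varphi_p(s) = \gamma(A,\lambda_n,\pi), \quad \text{where } A = \{w^p : p \in T\}.
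\]
If $w$ has length one, then $A = \{w_1\} \times T$ is a cylinder. If $w$ has length two, then
\[
  A = \big( \{w_1\} \times T \times \{w_2\} \times T \big) \cap \bigcap_{i=2}^{n+1} \big\{ v \in \{0,1\}^{2n+2} : v_i = v_{i+n+1} \big\}.
\]
Each of these $n+1$ sets is a cylinder or a disjoint union of two cylinders. In both cases, Lemmas~\ref{boolean} and \ref{cylinder} give
\[
  \abs{c_{s,L}(e_j)} \leq 4(n+1)^2 \cdot 2 \cdot 256 (2n+2)^4 = 2^{15}(n+1)^6 .
\]
Since $c_{s,L}$ is a homomorphism, every $c_{s,L}(a)$ is a product of at most $r$ such elements.
\end{proof}

We can now put the pieces together.

\begin{theorem}
\label{thm-main}
The finitely generated group $\Gamma$ embeds into $W(\Z)$, and it has no proper affine isometric action on any Banach space of non-trivial type. In particular, $W(\Z)$ does not have the Haagerup property.
\end{theorem}
\begin{proof}
Enumerate the words $u$ and list the sets $X_u$ one after the other, ordering each of them first by position and then by state. This identifies $X$ with the set of non-negative integers, and we let $\Gamma$ fix the negative integers. An element of $S$ preserves each $X_u$ and changes positions by at most one. So it moves every integer by at most $9$. As $S$ generates $\Gamma$, we obtain $\Gamma \subseteq W(\Z)$.

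The group $\Gamma$ is infinite and perfect. Hence the assertion about actions follows from Proposition~\ref{Gamma-par} and Theorem~\ref{thm-crit}.
\end{proof}

\begin{corollary}
The group $\Gamma$ has no proper affine isometric action on an $L^p$-space with $1 \leq p < \infty$. It has no proper uniformly Lipschitz affine action on a Banach space of non-trivial type.
\end{corollary}
\begin{proof}
The case $p>1$ is part of the theorem. The metric of an $L^1$-space is a conditionally negative definite kernel, so a proper action on such a space would imply the Haagerup property (see \cite{C-C-J-J-V}, Theorem~2.1.1). A uniformly Lipschitz affine action with linear part $\rho$ is isometric for the equivalent norm $\xi \mapsto \sup_g \norm{\rho(g)\xi}$, which again has non-trivial type.
\end{proof}

\begin{remark}
Non-trivial type cannot be replaced by reflexivity in Theorem~\ref{thm-main}. Every countable group has a proper affine isometric action on some reflexive Banach space by \cite{Br-Gu}.
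\end{remark}

\begin{remark}
Our copy of $\Gamma$ is supported on the non-negative integers. Every infinite connected locally finite graph contains a ray. So $\Gamma$ embeds into the group of permutations with bounded displacement of any such graph, and none of these groups has the Haagerup property.
\end{remark}

\section{Topological full groups}
\label{sec-full}

Let $\Z^d$ act on a compact, metrizable, totally disconnected space $Y$. The topological full group $\full{Y}$ consists of all homeomorphisms of the form $y \mapsto n(y) \cdot y$, where $n \colon Y \to \Z^d$ is continuous. It is countable. Unless we say otherwise, a subshift is a closed invariant subset of $\Sigma^{\Z}$ for a finite alphabet $\Sigma$, equipped with the shift $(\sigma y)_j = y_{j+1}$.

\subsection{Coding}

\begin{proposition}
\label{coding}
Let $Y$ be a subshift. Assume that there are distinct words $e$ and $f$ of the same length such that all bi-infinite concatenations of $e$ and $f$ lie in $Y$. Then $\Gamma$ embeds into $\full{Y}$.
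\end{proposition}
\begin{proof}
We first let $\Gamma$ act on infinite words. If $u \colon I \to \{0,1\}$ is defined on an arbitrary interval $I \subseteq \Z$, then the rule in Definition~\ref{def-Gamma} still defines permutations of $I \times Q$. The image of $(j,q)$ under a product of $m$ generators from $S$ can be computed in the finite word obtained by restricting $u$ to $I \cap [j-m,j+m]$. Therefore all relations of $\Gamma$ hold on $I \times Q$, and $\Gamma$ acts on this set.

The number of words of a given length which have a period in $\{1,2,3,4\}$ is bounded independently of the length. So some finite concatenation $z$ of $e$ and $f$ has length at least five and has no such period. Put
\[
  b_0 = zee, \quad b_1 = zef, \quad b_2 = zff.
\]
These are distinct words of the same length $N$.

For $y \in Y$, let $J(y)$ be the set of integers at which an occurrence of $b_0$ or $b_1$ in $y$ begins. By the choice of $z$, distinct elements of $J(y)$ differ by at least five. Hence $(j,q) \mapsto j+q$ identifies $J(y) \times Q$ with a subset of $\Z$. Split $J(y)$ into maximal arithmetic progressions with difference $N$. Each progression $J$ carries a finite or infinite binary word, which records whether $b_0$ or $b_1$ begins at $j \in J$. Thus $\Gamma$ acts on $J \times Q$. Letting $\Gamma$ fix all remaining integers, we obtain an action $g \mapsto g_y$ of $\Gamma$ on $\Z$.

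For fixed $g$, the integer $g_y(0)$ depends only on a bounded part of $y$. Moreover, $g_{\sigma^i y}(j) = g_y(i+j)-i$ for all $i,j \in \Z$. It follows that $\tilde{g}(y) = \sigma^{g_y(0)}(y)$ defines a homomorphism $g \mapsto \tilde{g}$ from $\Gamma$ to $\full{Y}$, and that $\tilde{g}(\sigma^i y) = \sigma^{g_y(i)}(y)$.

To prove injectivity, suppose that $g$ acts non-trivially on $X_u$, where $u = u_1 \dotsm u_l$. Consider the point
\[
  y = \dotsm b_2 \, b_2 \, b_{u_1} \dotsm b_{u_l} \, b_2 \, b_2 \dotsm
\]
of $Y$. The starting points of the $l$ blocks in the middle form a maximal progression in $J(y)$ which carries the word $u$. So $g_y(i) \neq i$ for some $i$. The point $y$ is not periodic, because it differs from a periodic point in a non-empty finite set of coordinates. Hence $\tilde{g}(\sigma^i y) \neq \sigma^i y$.
\end{proof}

In particular, $\Gamma$ embeds into the topological full group of the full shift $\{0,1\}^{\Z}$.

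\subsection{Sofic shifts}

A subshift is called sofic if it is the set of labels of the bi-infinite paths in a finite directed graph with labelled edges. Every shift of finite type is sofic. To deal with the case of zero entropy, we use the following standard argument, for which we claim no novelty.

\begin{lemma}
\label{countable}
The topological full group of a countable subshift $Y$ is amenable.
\end{lemma}
\begin{proof}
Let $F$ be the set of continuous maps $n \colon Y \to \Z$ for which $g_n \colon y \mapsto \sigma^{n(y)}(y)$ is bijective. With the product $n * n' = n \circ g_{n'} + n'$, this is a group which maps onto $\full{Y}$. For a closed invariant subset $C$ of $Y$, let $F_C$ be the normal subgroup of those $n$ which vanish on $C$.

The group $F_Y$ is trivial. If $C$ is the intersection of a chain of closed invariant sets $C_i$, then $F_C = \bigcup_i F_{C_i}$ by compactness. So by Zorn's lemma, there is a closed invariant set $C$ which is minimal subject to $F_C$ being amenable. We have to show that $C$ is empty.

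Otherwise, $C$ has an isolated point $y$, being countable and compact. Let $C'$ be the complement in $C$ of the orbit of $y$. This is a closed invariant set. Let $n \in F_{C'}$ act on $\Z$ by $j \mapsto j+n(\sigma^j y)$. The kernel of this action is $F_C$. If the orbit of $y$ is infinite, then the action is by finitely supported permutations, since the support of $n|_C$ is a compact subset of a discrete orbit. If $y$ has period $k$, then the action commutes with translation by $k$, so its image is virtually abelian. In both cases $F_{C'}$ is amenable, which contradicts the minimality of $C$.
\end{proof}

\begin{theorem}
\label{thm-sofic}
For a sofic shift $Y$, the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $Y$ has zero entropy.
\item[(ii)] $\full{Y}$ is amenable.
\item[(iii)] $\full{Y}$ has the Haagerup property.
\item[(iv)] $\full{Y}$ has a proper affine isometric action on a Banach space of non-trivial type.
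\item[(v)] $\Gamma$ does not embed into $\full{Y}$.
\end{enumerate}
\end{theorem}
\begin{proof}
The implications (ii) $\Rightarrow$ (iii) $\Rightarrow$ (iv) hold for all countable groups, and (iv) $\Rightarrow$ (v) follows from Theorem~\ref{thm-main}. So it suffices to show that either (i) and (ii) both hold, or (i) and (v) both fail.

By \cite{Li-Ma}, Theorem~3.3.2, we can present $Y$ by a finite graph in which distinct edges leaving the same vertex have distinct labels. Suppose that some vertex has two distinct first-return paths $\alpha$ and $\beta$. Then $\alpha\beta$ and $\beta\alpha$ are distinct closed paths of the same length at this vertex, so their labels $e$ and $f$ are distinct. All bi-infinite concatenations of $e$ and $f$ lie in $Y$. Hence $Y$ has positive entropy, and $\Gamma$ embeds into $\full{Y}$ by Proposition~\ref{coding}.

If there is no such vertex, then every strongly connected component of the graph is a single cycle or a single vertex without a loop. In this case, the number of paths of length $k$ grows at most polynomially in $k$, and every bi-infinite path is eventually periodic in both directions. Thus $Y$ has zero entropy and is countable. By Lemma~\ref{countable}, $\full{Y}$ is amenable.
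\end{proof}

\subsection{Minimal actions in higher rank}

By \cite{Ju-Mo}, the group $\Gamma$ does not embed into the topological full group of any minimal action of $\Z$ on the Cantor set. With a second direction available, we can arrange all binary words along the rows of a uniformly recurrent configuration. This idea is taken from \cite{El-Mo}.

\begin{theorem}
\label{thm-Zd}
There is a free minimal action of $\Z^2$ on the Cantor set, given by a subshift, whose topological full group contains $\Gamma$. This full group has no proper affine isometric action on any Banach space of non-trivial type. In particular, it does not have the Haagerup property.
\end{theorem}
\begin{proof}
Let $Y = \{0,1\}^{\Z}$, and enumerate its periodic points as $y^{(0)}, y^{(1)}, \dotsc$. For $j \in \Z$, let $\nu(j)$ be the $2$-adic valuation of the non-zero integer $3j+1$. Every non-negative integer is a value of $\nu$, and $\nu$ is constant on $j + 2^{\nu(j)+1}\Z$. Define $\zeta \in \{0,1\}^{\Z^2}$ by
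\[
  \zeta_{i,j} = y^{(\nu(j))}_i .
\]
Every finite part of $\zeta$ is repeated along a subgroup of finite index in $\Z^2$. So $\zeta$ is uniformly recurrent, and its orbit closure $M_0$ is minimal. The map $M_0 \to Y$ which reads off the row $j=0$ has closed image containing all periodic points. Hence it is surjective.

Let $M_1$ be the product of two Sturmian subshifts, with the two generators of $\Z^2$ acting on one factor each. This is a free $\Z^2$-subshift. Let $M$ be a minimal non-empty closed invariant subset of $M_0 \times M_1$. Then $M$ is a free minimal $\Z^2$-subshift, and therefore a Cantor set. It projects onto $M_0$ because $M_0$ is minimal. We obtain a continuous surjection $\kappa \colon M \to Y$ with $\kappa \circ T = \sigma \circ \kappa$, where $T$ is the horizontal shift.

The non-periodic points are dense in $Y$. So for each $g \in \full{Y}$, there is exactly one continuous map $n_g \colon Y \to \Z$ with $g(y) = \sigma^{n_g(y)}(y)$ for all $y$, and we have $n_{gh} = n_g \circ h + n_h$. Thus
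\[
  \bar{g}(\xi) = T^{n_g(\kappa(\xi))}(\xi)
\]
defines a homomorphism $g \mapsto \bar{g}$ from $\full{Y}$ to $\full{M}$. It is injective because $\kappa \circ \bar{g} = g \circ \kappa$ and $\kappa$ is surjective. Now apply Proposition~\ref{coding} and Theorem~\ref{thm-main}.
\end{proof}

\section{Open questions and further directions}
\label{future}

The endomorphisms $\psi_m$ in Theorem~\ref{thm-crit} depend on the action. For this reason, our proof does not produce a single infinite subset of $\Gamma$ which is bounded in all affine isometric actions on Hilbert spaces. We do not know whether some finitely generated subgroup of $W(\Z)$ has an infinite subset, or even an infinite subgroup, with relative property (T).

Our argument uses equivariance in an essential way, and it does not decide whether $\Gamma$ is exact or whether it embeds coarsely into a Hilbert space. Do all finitely generated subgroups of $W(\Z)$ have these properties?

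Finally, Theorem~\ref{thm-sofic} does not extend to arbitrary subshifts, since there are minimal subshifts of positive entropy and their topological full groups are amenable. It would be interesting to find a dynamical condition which characterizes the Haagerup property of $\full{Y}$ in general. In particular, is there a subshift whose topological full group has the Haagerup property without being amenable?

\end{document}
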